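\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[top=37mm,bottom=37mm,left=27mm,right=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\g}{\mathfrak}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}

\begin{document}
\title[The classification of polar homogeneous foliations]
{The classification of polar homogeneous foliations on symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all polar homogeneous foliations on symmetric spaces of noncompact type, with no restriction on the codimension, the rank or the number of irreducible factors. Each of them is assembled, through a horospherical decomposition, from foliations by points, foliations on rank one spaces and a linear foliation of a Euclidean space. Two of them are congruent exactly when their defining data differ by a symmetry of the Dynkin diagram.
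\end{abstract}

\maketitle

\section{Introduction}

A \emph{section} of a proper isometric action on a complete Riemannian manifold is a complete connected submanifold that meets every orbit and is perpendicular to the orbits wherever it meets them. Actions with a section are called \emph{polar}, and those with a flat section \emph{hyperpolar}. Gaussian elimination supplies an example. The unipotent upper triangular matrices act by $u\cdot P=uPu^{t}$ on the space $\mathsf{SL}(n,\R)/\mathsf{SO}(n)$ of positive definite matrices of determinant one, and the diagonal matrices form a flat section. If the elimination is done by blocks, then the block diagonal matrices form a section that is no longer flat. In both cases all orbits have the same dimension. When a polar action of a connected group has this property, its orbits are said to form a \emph{polar homogeneous foliation}. We allow the foliation by points and the foliation with a single leaf. Two foliations are \emph{congruent} if an isometry carries the leaves of one to the leaves of the other.

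Polar actions on irreducible symmetric spaces of compact type are well understood, through the work of Dadok~\cite{Dadok}, Podest\`a and Thorbergsson~\cite{PT}, Kollross and Lytchak~\cite{KL}, and others. In particular, the nontrivial ones are hyperpolar as soon as the rank is at least two~\cite{KL}. This fails for spaces of noncompact type, as the example above shows. There, complete lists of polar actions are known for real and complex hyperbolic spaces~\cite{Wu,DDK}.

The study of foliations on spaces of noncompact type began with Berndt and Tamaru~\cite{BT03}, who settled codimension one on irreducible spaces; Solonenko~\cite{Sol1} treated the reducible ones. Berndt, D\'iaz-Ramos and Tamaru~\cite{BDT} found all hyperpolar homogeneous foliations. They also observed that every boundary component is a section of some polar homogeneous foliation. Without the assumption of flatness there are results in two directions. D\'iaz-Ramos and Lorenzo-Naveiro~\cite{DL1} classified polar homogeneous foliations of codimension two on irreducible spaces. In rank one, Berndt and D\'iaz-Ramos~\cite{BD} dealt directly with complex hyperbolic spaces, and D\'iaz-Ramos and Lorenzo-Naveiro~\cite{DL2} recently completed the classification by treating the quaternionic and Cayley hyperbolic spaces. To our knowledge, the nonhyperpolar case has remained open when the rank is at least two and the codimension is at least three.

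In this paper we solve the problem in general. The statements need some notation, which is explained further in Section~\ref{sec:prelim}. Let $M=G/K$ be a symmetric space of noncompact type, $\g{g}=\g{k}\oplus\g{a}\oplus\g{n}$ an Iwasawa decomposition, $\Sigma$ the set of restricted roots and $\Lambda$ the set of simple roots. We write $\g{g}_\lambda$ for the root spaces and $H_\lambda\in\g{a}$ for the vector dual to $\lambda$. For $\Phi\subseteq\Lambda$, let $\Sigma_\Phi^+$ be the set of positive roots in the span of $\Phi$, and put
\[
\g{a}^\Phi=\bigoplus_{\alpha\in\Phi}\R H_\alpha,\qquad
\g{a}_\Phi=\g{a}\ominus\g{a}^\Phi,\qquad
\g{n}^\Phi=\bigoplus_{\lambda\in\Sigma_\Phi^+}\g{g}_\lambda,\qquad
\g{n}_\Phi=\g{n}\ominus\g{n}^\Phi,
\]
where $\ominus$ denotes the orthogonal complement. By the \emph{components} of $\Phi$ we mean its connected components $\Psi_1,\dots,\Psi_k$ in the Dynkin diagram. They give a horospherical decomposition
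\begin{equation}\label{eq:horo}
M\cong B_{\Psi_1}\times\dots\times B_{\Psi_k}\times A_\Phi\times N_\Phi .
\end{equation}
Here the boundary component $B_{\Psi_i}$ is an irreducible symmetric space of rank $\lvert\Psi_i\rvert$, the group $A_\Phi$ is a Euclidean space, and $N_\Phi$ is nilpotent.

\begin{thmx}\label{th:A}
Let $M$ be a connected Riemannian symmetric space of noncompact type. Every polar homogeneous foliation on $M$ is congruent, for some $\Phi\subseteq\Lambda$, to a product foliation
\[
\F_1\times\dots\times\F_k\times\F_0\times N_\Phi
\]
of~\eqref{eq:horo}. Here $\F_0$ is a foliation of $A_\Phi$ by parallel affine subspaces. For $i\geq1$, $\F_i$ is a polar homogeneous foliation on $B_{\Psi_i}$, and it is the foliation by points whenever $B_{\Psi_i}$ has rank at least two.
\end{thmx}

To make this explicit, choose a subset $\Phi\subseteq\Lambda$, a subspace $\g{b}_\Phi\subseteq\g{a}_\Phi$ and, for each component $\Psi$ of $\Phi$, subspaces $\g{b}^\Psi$ and $\g{v}^\Psi$ of one of the following types:
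\begin{enumerate}[\rm (I)]
\item $\g{b}^\Psi=\g{a}^\Psi$ and $\g{v}^\Psi=\g{n}^\Psi$;
\item $\Psi=\{\alpha\}$, $\g{b}^\Psi=\R H_\alpha$, and $\g{v}^\Psi$ is a nonzero proper abelian subspace of $\g{g}_\alpha$;
\item $\Psi=\{\alpha\}$, $\g{b}^\Psi=0$, and $\g{v}^\Psi$ is a nonzero abelian subspace of $\g{g}_\alpha$.
\end{enumerate}
Put $\g{b}=\g{b}_\Phi\oplus\bigoplus_\Psi\g{b}^\Psi$ and $\g{v}=\bigoplus_\Psi\g{v}^\Psi$. We call such a pair $(\g{b},\g{v})$ \emph{admissible}; it determines all the choices made. Extending the notation of~\cite{DL2}, we set
\[
\g{s}_{\g{b},\g{v}}=(\g{a}\ominus\g{b})\oplus(\g{n}\ominus\g{v}).
\]

\begin{thmx}\label{th:B}
Let $M$ be a connected Riemannian symmetric space of noncompact type.
\begin{enumerate}[\rm (i)]
\item If $(\g{b},\g{v})$ is admissible, then $\g{s}_{\g{b},\g{v}}$ is the Lie algebra of a closed connected subgroup $S_{\g{b},\g{v}}$ of $G$ whose orbits form a polar homogeneous foliation $\F_{\g{b},\g{v}}$.
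\item Every polar homogeneous foliation on $M$ is congruent to $\F_{\g{b},\g{v}}$ for some admissible pair $(\g{b},\g{v})$.
\end{enumerate}
\end{thmx}

We also determine the repetitions in this list. Let $\Gamma$ be the finite group of orthogonal transformations of $\g{a}\cong\g{a}^*$ that preserve $\Lambda$, $\Sigma$ and the multiplicities $\dim\g{g}_\lambda$. Its elements are the symmetries of the Dynkin diagram that respect multiplicities and lengths of roots.

\begin{thmx}\label{th:C}
Let $(\g{b},\g{v})$ and $(\g{b}',\g{v}')$ be admissible pairs. Then $\F_{\g{b},\g{v}}$ and $\F_{\g{b}',\g{v}'}$ are congruent if and only if there is $\sigma\in\Gamma$ such that
\[
\sigma\g{b}=\g{b}'\qquad\text{and}\qquad
\dim(\g{v}\cap\g{g}_\alpha)=\dim(\g{v}'\cap\g{g}_{\sigma\alpha})\quad\text{for all }\alpha\in\Lambda.
\]
\end{thmx}

Thus the set of congruence classes is the quotient by $\Gamma$ of a finite disjoint union of real Grassmannians, which record the choice of $\g{b}_\Phi$.

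The \emph{canonical extension}~\cite{BT13} of a foliation of $B_\Phi=B_{\Psi_1}\times\dots\times B_{\Psi_k}$ is obtained by multiplying its leaves by $A_\Phi\times N_\Phi$. The second assertion of the next corollary specializes in codimension two to the main theorem of~\cite{DL1}.

\begin{corollary}\label{cor:sections}
A section of a polar homogeneous foliation on $M$ is a Riemannian product of a Euclidean space, a boundary component and real hyperbolic spaces, where any of the factors may be absent. If the section is irreducible and not flat, then the foliation is congruent to the canonical extension of either the foliation by points of an irreducible boundary component, or a polar homogeneous foliation on a boundary component of rank one.
\end{corollary}

A foliation is \emph{harmonic} if its leaves are all minimal. Tamaru~\cite{Tamaru} proved that the orbits of $A_\Phi N_\Phi$ form a harmonic foliation, and the harmonic nonhyperpolar foliations of codimension two were identified in~\cite{DL1}. The general answer is as follows.

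\begin{corollary}\label{cor:harmonic}
A polar homogeneous foliation on $M$ is harmonic if and only if it is congruent to the orbit foliation of a connected group with Lie algebra $\g{z}\oplus\g{n}_\Phi$, where $\Phi\subseteq\Lambda$ and $\g{z}$ is a subspace of $\g{a}_\Phi$ containing $\sum_{\lambda\in\Sigma^+\setminus\Sigma_\Phi^+}(\dim\g{g}_\lambda)H_\lambda$.
\end{corollary}

\begin{remark}
The earlier classifications are special cases of Theorem~\ref{th:B}, and its proof does not use them. The hyperpolar foliations of~\cite{BDT} are those in which all components have type~(III) and $\dim\g{v}^\Psi=1$. The two families of~\cite{DL1} are those with one component, $\g{b}_\Phi=0$ and $\dim\g{b}+\dim\g{v}=2$. For $\lvert\Lambda\rvert=1$ we obtain the list of~\cite{DL2}. If $M$ is reducible, the metrics of its factors may be scaled independently; in~\cite{DL1} the metric has to be a multiple of the Killing metric.
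\end{remark}

The building blocks of our examples come from~\cite{BDT,BD,DL1,DL2}. The way of assembling them is that of~\cite{BDT}, and Dom\'inguez-V\'azquez~\cite{DV} showed that canonical extension preserves polarity. Our contribution is that there are no other examples, together with Theorem~\ref{th:C}.

As in~\cite{BDT,DL1}, the proof begins by reducing to a subalgebra $\g{s}\subseteq\g{t}\oplus\g{a}\oplus\g{n}$, with $\g{t}$ an abelian subalgebra of $\g{k}$ centralizing $\g{a}$. The new step is to choose the base leaf before studying its normal space. By the Jordan decomposition, there is a leaf whose tangent space, viewed in $\g{a}\oplus\g{n}$, is invariant under the projection $\g{z}$ of $\g{s}$ to $\g{a}$. Polarity makes this tangent space invariant under $\g{a}\ominus\g{z}$ as well. It therefore splits along the root spaces, and the rest of the argument can be done one root at a time, with no appeal to the classification of totally geodesic submanifolds.

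The paper is organized as follows. Section~\ref{sec:prelim} collects notation and the known results that we use. In Section~\ref{sec:examples} we prove Theorem~\ref{th:B}(i), compute the sections and the mean curvature of the examples, and deduce Theorem~\ref{th:A} and the corollaries from Theorem~\ref{th:B}. Theorem~\ref{th:B}(ii) is proved in Section~\ref{sec:proofB}, and Theorem~\ref{th:C} in Section~\ref{sec:proofC}.

\section{Preliminaries}\label{sec:prelim}

Our references for the general theory are~\cite{Helgason,Knapp}. Statements of~\cite{DL1} are numbered as in its arXiv version.

\subsection{Symmetric spaces and restricted roots}\hfill

Let $G$ be the identity component of the isometry group of $M$, and $K$ the stabilizer of a point $o\in M$. Let $\g{g}=\g{k}\oplus\g{p}$ be the Cartan decomposition and $\theta$ the Cartan involution. Multiplying the Killing form by a suitable positive constant on each simple ideal of $\g{g}$, we obtain an invariant form $\mathcal{B}$ whose restriction to $\g{p}\cong T_oM$ is the metric of $M$. We use the inner product $\langle X,Y\rangle=-\mathcal{B}(X,\theta Y)$ on $\g{g}$. It is preserved by $\theta$ and by all isometries that fix $o$, and it satisfies
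\[
\ad(X)^*=-\ad(\theta X).
\]
For a subspace $\g{w}\subseteq\g{g}$, the orthogonal projections of a vector $X$ and of a subspace $\g{s}$ to $\g{w}$ are written $X_{\g{w}}$ and $\g{s}_{\g{w}}$.

Fix a maximal abelian subspace $\g{a}\subseteq\g{p}$. It gives an orthogonal decomposition $\g{g}=\g{k}_0\oplus\g{a}\oplus\bigoplus_{\lambda\in\Sigma}\g{g}_\lambda$, where $\g{k}_0$ is the centralizer of $\g{a}$ in $\g{k}$. We put $\g{g}_0=\g{k}_0\oplus\g{a}$, and $\g{g}_\lambda=0$ if $\lambda\notin\Sigma\cup\{0\}$. Choose positive roots $\Sigma^+$ with simple roots $\Lambda$, and let $\g{n}=\bigoplus_{\lambda\in\Sigma^+}\g{g}_\lambda$. This algebra is generated by the $\g{g}_\alpha$ with $\alpha\in\Lambda$. It is graded by the subspaces $\g{n}^j$, where $\g{n}^j$ is the sum of the $\g{g}_\lambda$ such that $\lambda$ is a sum of $j$ simple roots. The group $AN$ with Lie algebra $\g{a}\oplus\g{n}$ is simply transitive on $M$, and its connected Lie subgroups are closed.

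For $\alpha\in\Lambda$, the reflection $s_\alpha$ preserves multiplicities and permutes $\Sigma^+\setminus\{\alpha,2\alpha\}$. Two distinct simple roots are \emph{adjacent} if they are not orthogonal.

For $X\in\g{n}$ we abbreviate $\xi_X=(1-\theta)X\in\g{p}$. If $H\in\g{a}$ and $X,Y\in\g{n}$, then $\langle\xi_X,\xi_Y\rangle=2\langle X,Y\rangle$ and
\begin{equation}\label{eq:brackets}
[H,\xi_X]=(1+\theta)[H,X],\qquad
[\xi_X,\xi_Y]=(1+\theta)\bigl([X,Y]-[\theta X,Y]\bigr).
\end{equation}
If $X,Y\in\g{g}_\lambda$, then
\begin{equation}\label{eq:Hlambda}
(1-\theta)[\theta X,Y]=[\theta X,Y]+[\theta Y,X]=2\langle X,Y\rangle H_\lambda.
\end{equation}

\begin{lemma}\label{lem:sl2}
Let $\alpha\in\Lambda$ and let $X\in\g{g}_\alpha$ be nonzero.
\begin{enumerate}[\rm (i)]
\item $[X,\g{g}_\alpha]=\g{g}_{2\alpha}$.
\item If $\beta\in\Lambda$ is adjacent to $\alpha$ and $k=-2\langle\alpha,\beta\rangle/\lvert\alpha\rvert^2$, then $k\geq1$ and $\ad(X)^k\colon\g{g}_\beta\to\g{g}_{\beta+k\alpha}$ is bijective.
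\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:Hlambda}, the vectors $X$, $\theta X$, $H_\alpha$ span a copy of $\g{sl}(2,\R)$. The sums $\bigoplus_{j}\g{g}_{j\alpha}$ and $\bigoplus_{j}\g{g}_{\beta+j\alpha}$ are modules over it. Their summands are the weight spaces of $2H_\alpha/\lvert\alpha\rvert^2$, with weights $2j$ and $2j-k$ respectively. In any finite-dimensional module, the raising operator maps the space of weight $2$ onto that of weight $4$, and its $k$-th power maps the space of weight $-k$ bijectively to that of weight $k$.
\end{proof}

\subsection{Boundary components and horospherical decompositions}\hfill

Details on the following facts can be found in~\cite[Section~3]{BDT}. For $\Phi\subseteq\Lambda$, let $\g{g}^\Phi$ be the subalgebra generated by $\g{n}^\Phi$ and $\theta\g{n}^\Phi$. It is semisimple and $\theta$-stable, with Iwasawa subalgebra $\g{a}^\Phi\oplus\g{n}^\Phi$. It centralizes $\g{a}_\Phi$ and normalizes $\g{n}_\Phi$, which is an ideal of $\g{a}\oplus\g{n}$. The orbit $B_\Phi$ through $o$ of the corresponding connected group is a totally geodesic submanifold, the \emph{boundary component} of $\Phi$.

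As $\Psi$ runs over the components of $\Phi$, the sets $\Sigma_\Psi^+$ partition $\Sigma_\Phi^+$. The algebras $\g{g}^\Psi$ commute and are mutually orthogonal, and $B_\Phi$ is the Riemannian product of the $B_\Psi$. With $A_\Phi=\Exp\g{a}_\Phi$ and $N_\Phi=\Exp\g{n}_\Phi$, the diffeomorphism~\eqref{eq:horo} is the map $B_\Phi\times A_\Phi\times N_\Phi\to M$ given by $(x,a,n)\mapsto na\cdot x$.

\subsection{Solvable subalgebras}\hfill

We use two results on solvable groups. The first is due to Mostow~\cite{Mostow}, and we quote it in the form given in~\cite[Theorem~2.2]{DL1}.

\begin{theorem}\label{th:Mostow}
Every solvable subalgebra of $\g{g}$ is conjugate under $G$ to a subalgebra of $\tilde{\g{t}}\oplus\g{a}_\Phi\oplus\g{n}_\Phi$, for some $\Phi\subseteq\Lambda$ and some abelian subalgebra $\tilde{\g{t}}$ of $\g{k}_0\oplus(1+\theta)\g{n}^\Phi$.
\end{theorem}

The second is the fixed point theorem of Vinberg~\cite{Vinberg}. It is needed only for Theorem~\ref{th:C}.

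\begin{theorem}\label{th:Vinberg}
A connected Lie group of real triangular matrices has a fixed point in every nonempty closed invariant subset of the real projective space.
\end{theorem}

\subsection{Polar actions}\hfill

Let $L$ be a closed connected subgroup of $G$ all of whose orbits have the same dimension. By~\cite[Propositions~2.1 and~2.2]{BDT}, all these orbits are principal, and they are also the orbits of a closed connected solvable subgroup of $G$. The normal space of $L\cdot o$ at $o$ is
\[
\g{l}_{\g{p}}^\perp=\{\xi\in\g{p}:\langle\xi,\g{l}\rangle=0\}.
\]
A subspace $\g{q}\subseteq\g{p}$ is a \emph{Lie triple system} if $[[\g{q},\g{q}],\g{q}]\subseteq\g{q}$. In that case $\hat{\g{q}}=[\g{q},\g{q}]\oplus\g{q}$ is a subalgebra and $\Exp(\g{q})\cdot o$ is totally geodesic. Every complete connected totally geodesic submanifold through $o$ arises in this way.

The following criterion is~\cite[Theorem~4.1]{BDT}; see also~\cite{Gorodski}. It is stated there for the Killing metric, so we include the argument.

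\begin{proposition}\label{prop:criterion}
Let $L$ be as above and $\g{q}=\g{l}_{\g{p}}^\perp$. The action of $L$ is polar if and only if $\g{q}$ is a Lie triple system and $[\g{q},\g{q}]$ is orthogonal to $\g{l}$. In this case $\mathcal{S}=\Exp(\g{q})\cdot o$ is a section.
\end{proposition}

\begin{proof}
Sections are totally geodesic, and their tangent spaces are the normal spaces of the principal orbits. Hence the action is polar if and only if $\g{q}$ is a Lie triple system and $\mathcal{S}$ is a section. Assume that $\g{q}$ is a Lie triple system. Since $L\cdot o$ is closed, every point of $M$ lies on a geodesic normal to $L\cdot o$, so $\mathcal{S}$ meets all orbits. For $\xi\in\g{q}$, the isometry $\Exp(\xi)$ preserves $\mathcal{S}$. Thus $\mathcal{S}$ is perpendicular to the orbit at $\Exp(\xi)\cdot o$ if and only if $e^{-\ad(\xi)}\g{l}\perp\g{q}$, that is, $\g{l}\perp e^{-\ad(\xi)}\g{q}$. If this holds for all $\xi\in\g{q}$, differentiating at $\xi=0$ gives $\g{l}\perp[\g{q},\g{q}]$. The converse follows from $e^{-\ad(\xi)}\g{q}\subseteq\hat{\g{q}}$.
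\end{proof}

\section{Examples of polar homogeneous foliations}\label{sec:examples}

In this section $(\g{b},\g{v})$ is an admissible pair and $\Phi$ is the associated subset of $\Lambda$. We put
\[
\g{z}=\g{a}\ominus\g{b},\qquad
\g{u}=\g{n}\ominus\g{v},\qquad
u(\lambda)=\dim(\g{u}\cap\g{g}_\lambda),
\]
so that $\g{s}_{\g{b},\g{v}}=\g{z}\oplus\g{u}$, and $u$ vanishes outside $\Sigma^+$.

\begin{lemma}\label{lem:u}
\begin{enumerate}[\rm (i)]
\item The subspace $\g{u}$ is an ideal of $\g{a}\oplus\g{n}$.
\item If $\alpha\in\Phi$, then $s_\alpha\g{b}=\g{b}$, and $u(s_\alpha\lambda)=u(\lambda)$ for every root $\lambda$ not proportional to $\alpha$.
\item If $\alpha\in\Lambda$ and $u(\alpha)=0$, then $\alpha\in\Phi$ and $u(2\alpha)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The space $\g{u}=\g{n}_\Phi\oplus\bigoplus_\Psi(\g{n}^\Psi\ominus\g{v}^\Psi)$ is a sum of subspaces of root spaces, so it is normalized by $\g{a}$. The quotient $\g{n}/\g{n}_\Phi$ is the direct product of the algebras $\g{n}^\Psi$, and each $\g{n}^\Psi\ominus\g{v}^\Psi$ is either zero or contains $[\g{n}^\Psi,\g{n}^\Psi]$. This proves~(i).

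(ii) The vector $H_\alpha$ lies in $\g{b}$ or is orthogonal to $\g{b}$, so $s_\alpha\g{b}=\g{b}$. Let $\lambda$ be a root not proportional to $\alpha$. If $\lambda$ is negative, then so is $s_\alpha\lambda$, and $u$ vanishes on both. The set $\Sigma^+\setminus\Sigma_\Phi^+$ is invariant under $s_\alpha$, and on it $u$ is the multiplicity. Finally, let $\lambda\in\Sigma_\Psi^+$ for a component $\Psi$. If $\alpha\notin\Psi$, then $s_\alpha\lambda=\lambda$. If $\alpha\in\Psi$, then $\lvert\Psi\rvert\geq2$, so $\Psi$ has type~(I) and $u(\lambda)=u(s_\alpha\lambda)=0$.

(iii) Here $\g{g}_\alpha\subseteq\g{v}$, so $\alpha\in\Phi$. Either the component of $\alpha$ has type~(I), or $\g{g}_\alpha$ is abelian and $\g{g}_{2\alpha}=0$ by Lemma~\ref{lem:sl2}(i).
\end{proof}

The next result contains Theorem~\ref{th:B}(i). We use the convention $\R\mathsf{H}^1=\R$.

\begin{theorem}\label{th:examples}
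The subspace $\g{s}_{\g{b},\g{v}}$ is a subalgebra, and the corresponding connected subgroup $S_{\g{b},\g{v}}$ is closed and acts freely and polarly on $M$. Its section through $o$ is the Riemannian product of a Euclidean space of dimension $\dim\g{b}_\Phi$ and one factor $\mathcal{S}_\Psi$ for each component $\Psi$ of $\Phi$. For type~{\rm(I)}, $\mathcal{S}_\Psi=B_\Psi$. For types~{\rm(II)} and~{\rm(III)}, with $\Psi=\{\alpha\}$ and $d=\dim\g{v}^\Psi$, the factor $\mathcal{S}_\Psi$ is $\R\mathsf{H}^{d+1}$ and $\R\mathsf{H}^{d}$ respectively, with curvature $-\lvert\alpha\rvert^2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:u}(i), $\g{s}_{\g{b},\g{v}}$ is a subalgebra of $\g{a}\oplus\g{n}$. Hence $S_{\g{b},\g{v}}$ is closed and acts freely. The normal space at $o$ is $\g{q}=\g{b}_\Phi\oplus\bigoplus_\Psi\g{q}^\Psi$, where $\g{q}^\Psi=\g{b}^\Psi\oplus(1-\theta)\g{v}^\Psi\subseteq\g{g}^\Psi$. These summands are mutually orthogonal and commute with one another. By~\eqref{eq:brackets}, for each of the three types we have
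\[
[\g{q}^\Psi,\g{q}^\Psi]\subseteq\g{k}_0\oplus(1+\theta)\g{v}^\Psi,
\]
and the right-hand side is orthogonal to $\g{s}_{\g{b},\g{v}}$. By Proposition~\ref{prop:criterion}, it remains to show that each $\g{q}^\Psi$ is a Lie triple system of the stated kind. For type~(I), $\g{q}^\Psi=T_oB_\Psi$.

Let $\g{w}$ be an abelian subspace of $\g{g}_\alpha$. We claim that
\begin{equation}\label{eq:constant}
[[x,y],z]=\lvert\alpha\rvert^2\bigl(\langle y,z\rangle x-\langle x,z\rangle y\bigr)
\quad\text{for all }x,y,z\in\R H_\alpha\oplus(1-\theta)\g{w}.
\end{equation}
The curvature tensor of $M$ is $R(x,y)z=-[[x,y],z]$, so the claim settles types~(II) and~(III).

For $U,V,W\in\g{w}$ put $\tau(U,V,W)=[[\theta U,V],W]$. This is symmetric in $V$ and $W$, because $[V,W]=0$. By~\eqref{eq:Hlambda}, $\tau(U,V,W)+\tau(V,U,W)=2\lvert\alpha\rvert^2\langle U,V\rangle W$. These two properties determine $\tau$, since a trilinear map that is skew in its first two arguments and symmetric in its last two is zero. Hence
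\[
\tau(U,V,W)=\lvert\alpha\rvert^2\bigl(\langle U,V\rangle W+\langle U,W\rangle V-\langle V,W\rangle U\bigr).
\]
Now $[\xi_U,\xi_V]=[\theta V,U]-[\theta U,V]$ lies in $\g{k}_0$. Therefore $[[\xi_U,\xi_V],H_\alpha]=0$ and
\[
[[\xi_U,\xi_V],\xi_W]=2\lvert\alpha\rvert^2\bigl(\langle V,W\rangle\xi_U-\langle U,W\rangle\xi_V\bigr).
\]
From $[H_\alpha,\xi_U]=\lvert\alpha\rvert^2(1+\theta)U$ and~\eqref{eq:Hlambda} we also get
\[
[[H_\alpha,\xi_U],H_\alpha]=-\lvert\alpha\rvert^4\xi_U,\qquad
[[H_\alpha,\xi_U],\xi_V]=2\lvert\alpha\rvert^2\langle U,V\rangle H_\alpha.
\]
These four identities give~\eqref{eq:constant}.
\end{proof}

\begin{lemma}\label{lem:choices}
If $(\g{b},\g{v})$ and $(\g{b},\g{v}')$ are admissible and $\dim(\g{v}\cap\g{g}_\alpha)=\dim(\g{v}'\cap\g{g}_\alpha)$ for all $\alpha\in\Lambda$, then $\F_{\g{b},\g{v}}$ and $\F_{\g{b},\g{v}'}$ are congruent.
\end{lemma}

\begin{proof}
Both pairs have the same set $\Phi$. They can differ only at components $\{\alpha\}$ where both have abelian subspaces of $\g{g}_\alpha$ of the same dimension. By~\cite[Lemma~3.2 and its proof]{DL1}, the connected group with Lie algebra $\g{k}_0\cap\g{g}^{\{\alpha\}}$ is transitive on the abelian subspaces of $\g{g}_\alpha$ of any given dimension. This group centralizes $\g{a}$ and $\g{g}^\Psi$ for all other components $\Psi$, and it preserves each root space. We can therefore move $\g{v}$ to $\g{v}'$ one component at a time.
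\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A} and Corollary~\ref{cor:sections}, assuming Theorem~\ref{th:B}]
Let $Z=\Exp(\g{a}_\Phi\ominus\g{b}_\Phi)$, and let $S^\Psi$ be the connected group with Lie algebra $(\g{a}^\Psi\ominus\g{b}^\Psi)\oplus(\g{n}^\Psi\ominus\g{v}^\Psi)$. Then $S_{\g{b},\g{v}}=N_\Phi Z\prod_\Psi S^\Psi$. The groups $S^\Psi$ commute with one another and with $A_\Phi$. Hence, in the decomposition~\eqref{eq:horo}, the orbit of the point $((x_\Psi)_\Psi,a,n)$ is
\[
\prod_\Psi(S^\Psi\cdot x_\Psi)\times Za\times N_\Phi.
\]
For type~(I) the group $S^\Psi$ is trivial. For the other types $B_\Psi$ has rank one, and the orbits of $S^\Psi$ form a polar homogeneous foliation of $B_\Psi$, by Theorem~\ref{th:examples} applied to this space. This proves Theorem~\ref{th:A}.

The first assertion of Corollary~\ref{cor:sections} follows from Theorem~\ref{th:examples}. Every factor $\mathcal{S}_\Psi$ has positive dimension. So if the section is irreducible and not flat, then $\Phi$ is connected and $\g{b}_\Phi=0$. In this case $Z=A_\Phi$, and the foliation is a canonical extension.
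\end{proof}

We finish the section with the mean curvature of the leaves, that is, the trace of their second fundamental form. The computation extends those of~\cite[Section~3]{DL1}. Let $\Theta$ be the set of $\alpha\in\Phi$ such that $\{\alpha\}$ is a component of type~(III). Put $\g{w}=\bigoplus_{\alpha\in\Theta}\g{v}^{\{\alpha\}}$ and $H_{\g{u}}=\sum_{\lambda\in\Sigma^+}u(\lambda)H_\lambda$. By Lemma~\ref{lem:u}(ii), the roots not proportional to $\alpha\in\Phi$ contribute to $H_{\g{u}}$ a vector fixed by $s_\alpha$. Thus
\begin{equation}\label{eq:Hu}
\alpha(H_{\g{u}})=\lvert\alpha\rvert^2\bigl(u(\alpha)+2u(2\alpha)\bigr)\qquad\text{for all }\alpha\in\Phi.
\end{equation}

\begin{proposition}\label{prop:mean}
Every leaf of $\F_{\g{b},\g{v}}$ is congruent to the leaf through $g\cdot o$, where $g=\Exp(V)$ for some $V=\sum_{\alpha\in\Theta}V_\alpha\in\g{w}$, with $V_\alpha\in\g{g}_\alpha$. The mean curvature vector of this leaf at $g\cdot o$, translated to $o$ by $g^{-1}$, is
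\[
\mathcal{H}=(H_{\g{u}})_{\g{b}}+\sum_{\alpha\in\Theta}
\frac{\lvert\alpha\rvert^2\bigl(1+u(\alpha)+2u(2\alpha)\bigr)}{2+\lvert\alpha\rvert^2\lvert V_\alpha\rvert^2}\,\nu_\alpha,
\qquad\nu_\alpha=\lvert V_\alpha\rvert^2H_\alpha-\xi_{V_\alpha}.
\]
\end{proposition}

\begin{proof}
The space $\g{w}$ is abelian, and $\g{n}\ominus\g{w}$ is an ideal of $\g{a}\oplus\g{n}$. Hence $AN=P\Exp(\g{w})$, where $P$ is the connected group with Lie algebra $\g{a}\oplus(\g{n}\ominus\g{w})$. Since $[\g{z},\g{v}^\Psi]=0$ for types~(I) and~(II), the group $P$ normalizes $S_{\g{b},\g{v}}$. This gives the first assertion.

The isometry $g^{-1}$ maps the leaf through $g\cdot o$ to the orbit through $o$ of the group with Lie algebra
\[
\Ad(g^{-1})\g{s}_{\g{b},\g{v}}=(\g{a}_\Phi\ominus\g{b}_\Phi)\oplus\bigoplus_{\alpha\in\Theta}\R Y_\alpha\oplus\g{u},
\qquad Y_\alpha=H_\alpha+\lvert\alpha\rvert^2V_\alpha .
\]
The projections of these summands to $\g{p}$ are mutually orthogonal. The normal space at $o$ is the orthogonal sum of $\g{b}$, the spaces $\R\nu_\alpha$ and a subspace of $(1-\theta)\g{v}$. For $X$ in the above Lie algebra, the second fundamental form evaluated on $(X_{\g{p}},X_{\g{p}})$ is the normal part of $[X_{\g{k}},X_{\g{p}}]=\frac12[\theta X,X]$.

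This bracket vanishes for $X\in\g{a}$, and it equals $\lvert X_{\g{p}}\rvert^2H_\lambda$ for $X\in\g{g}_\lambda$. So $\g{u}$ contributes to $\mathcal{H}$ the normal part of $H_{\g{u}}$. As $\lvert\nu_\alpha\rvert^2=\lvert V_\alpha\rvert^2(2+\lvert\alpha\rvert^2\lvert V_\alpha\rvert^2)$, this normal part is
\[
(H_{\g{u}})_{\g{b}}+\sum_{\alpha\in\Theta}\frac{\alpha(H_{\g{u}})}{2+\lvert\alpha\rvert^2\lvert V_\alpha\rvert^2}\,\nu_\alpha.
\]
Finally, $\frac12[\theta Y_\alpha,Y_\alpha]=\frac12\lvert\alpha\rvert^4\nu_\alpha$ and $\lvert(Y_\alpha)_{\g{p}}\rvert^2=\frac12\lvert\alpha\rvert^2(2+\lvert\alpha\rvert^2\lvert V_\alpha\rvert^2)$. Adding these contributions and using~\eqref{eq:Hu} gives the formula.
\end{proof}

In particular, the leaves of $\F_{\g{b},\g{v}}$ are all congruent to each other if and only if no component has type~(III).

\begin{proof}[Proof of Corollary~\ref{cor:harmonic}, assuming Theorem~\ref{th:B}]
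By Proposition~\ref{prop:mean}, $\F_{\g{b},\g{v}}$ is harmonic if and only if $\Theta=\emptyset$ and $H_{\g{u}}\in\g{z}$. A component $\{\alpha\}$ of type~(II) has $H_\alpha\in\g{b}$ and, by~\eqref{eq:Hu}, $\alpha(H_{\g{u}})>0$. This is incompatible with $H_{\g{u}}\in\g{z}$. So the foliation is harmonic if and only if all components have type~(I) and $H_{\g{u}}\in\g{z}$. The pairs with all components of type~(I) are exactly those with $\g{u}=\g{n}_\Phi$ and $\g{z}\subseteq\g{a}_\Phi$.
\end{proof}

\section{Proof of Theorem~\ref{th:B}}\label{sec:proofB}

Let $\F$ be a polar homogeneous foliation on $M$. Its leaves are the orbits of a closed connected solvable subgroup $S$ of $G$, with Lie algebra $\g{s}$. Conjugating $S$ replaces $\F$ by a congruent foliation, and Proposition~\ref{prop:criterion} applies to every conjugate of $S$. We always write $\g{q}=\g{s}_{\g{p}}^\perp$. Thus $\g{q}$ is a Lie triple system, and
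\begin{equation}\label{eq:polar}
\text{the subalgebra }\hat{\g{q}}=[\g{q},\g{q}]\oplus\g{q}\text{ is orthogonal to }\g{s}.
\end{equation}

The first reduction is~\cite[Proposition~4.2]{DL1}. We recall its proof, to make clear that it holds for our metrics.

\begin{proposition}\label{prop:tan}
After conjugating $S$, we have $\g{s}\subseteq\g{t}\oplus\g{a}\oplus\g{n}$ for an abelian subalgebra $\g{t}$ of $\g{k}_0$.
\end{proposition}

\begin{proof}
We may assume that $\g{s}\subseteq\tilde{\g{t}}\oplus\g{a}_\Phi\oplus\g{n}_\Phi$ as in Theorem~\ref{th:Mostow}. If $\lambda\in\Sigma_\Phi^+$ and $X\in\g{g}_\lambda$, then $H_\lambda$ and $\xi_X$ lie in $\g{q}$. By~\eqref{eq:polar}, their bracket $\lvert\lambda\rvert^2(1+\theta)X$ is orthogonal to $\g{s}$. Hence the $\tilde{\g{t}}$-component of each element of $\g{s}$ lies in $\g{t}=\tilde{\g{t}}\cap\g{k}_0$.
\end{proof}

Note that $\theta\g{n}$ is now orthogonal to $\g{s}$. The rest of the proof has three steps. We first choose a leaf adapted to the root space decomposition, then remove the torus part of $\g{s}$, and finally identify the resulting subalgebra of $\g{a}\oplus\g{n}$.

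\subsection{The choice of a leaf}\hfill

The next lemma is an application of the Jordan decomposition and does not involve polarity.

\begin{lemma}\label{lem:position}
There is $g\in N$ such that $\Ad(g)\g{s}$ is normalized by its orthogonal projections to $\g{t}$ and to $\g{a}$.
\end{lemma}

\begin{proof}
Let $\g{d}=\g{s}_{\g{t}\oplus\g{a}}$. Conjugating by $N$ does not change $\g{d}$, because $\Ad(g)X-X\in\g{n}$ for $g\in N$ and $X\in\g{t}\oplus\g{a}\oplus\g{n}$.

For $T\in\g{t}$ and $H\in\g{a}$, the operator $\ad(T+H)$ is normal, with adjoint $\ad(-T+H)$. These operators commute, so $\g{g}\otimes\mathbb{C}$ is a direct sum of weight spaces of $\g{d}$. Choose $D\in\g{d}$ at which distinct weights take distinct values. The weight spaces are then the eigenspaces of $\ad(D)$. If $T+H\in\g{d}$, both $\ad(T+H)$ and its adjoint act by a scalar on each weight space, so they are polynomials in $\ad(D)$. Consequently, every subspace of $\g{g}$ that is invariant under $\ad(D)$ is invariant under $\ad(T)$ and under $\ad(H)$. It therefore suffices to find $g\in N$ such that $D$ normalizes $\Ad(g)\g{s}$.

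Take $X=D+\sum_{j\geq1}Y_j\in\g{s}$ with $Y_j\in\g{n}^j$, and suppose that $[D,Y_j]=0$ for all $j<k$. Since $\ad(D)$ is semisimple and preserves $\g{n}^k$, we can write $Y_k=Y_k'+[D,Z]$ with $Y_k',Z\in\g{n}^k$ and $[D,Y_k']=0$. Then
\[
\Ad(\Exp Z)X\equiv X-[D,Z]=D+\sum_{j<k}Y_j+Y_k'+\sum_{j>k}Y_j\pmod{\textstyle\bigoplus_{j>k}\g{n}^j}.
\]
By induction on $k$, there is $g\in N$ with $\Ad(g)X=D+Y$, where $Y\in\g{n}$ and $[D,Y]=0$. As $\ad(Y)$ is nilpotent, $\ad(D)$ is the semisimple part of $\ad(D+Y)$, and hence a polynomial in it. Since $D+Y$ belongs to the subalgebra $\Ad(g)\g{s}$, it follows that $D$ normalizes $\Ad(g)\g{s}$.
\end{proof}

From now on we assume that $\g{s}$ is normalized by $\g{s}_{\g{t}}$ and by $\g{z}=\g{s}_{\g{a}}$. We put
\[
\g{b}=\g{a}\ominus\g{z},\qquad\tilde{\g{s}}=\g{s}_{\g{a}\oplus\g{n}}.
\]
Let $E\in\g{s}_{\g{t}}\oplus\g{z}$ and $X\in\tilde{\g{s}}$. Choosing $T\in\g{t}$ with $T+X\in\g{s}$, we get $[E,X]=[E,T+X]\in\g{s}$. Thus
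\begin{equation}\label{eq:normalize}
[\g{s}_{\g{t}}\oplus\g{z},\tilde{\g{s}}]\subseteq\g{s}\cap\g{n}\subseteq\tilde{\g{s}}.
\end{equation}

\begin{proposition}\label{prop:split}
There are orthogonal decompositions $\g{g}_\lambda=\g{u}_\lambda\oplus\g{v}_\lambda$, $\lambda\in\Sigma^+$, invariant under $\g{s}_{\g{t}}$, such that the spaces $\g{u}=\bigoplus_\lambda\g{u}_\lambda$ and $\g{v}=\bigoplus_\lambda\g{v}_\lambda$ satisfy
\[
\tilde{\g{s}}=\g{z}\oplus\g{u},\qquad\g{q}=\g{b}\oplus(1-\theta)\g{v}.
\]
\end{proposition}

\begin{proof}
Let $\tilde{\g{s}}^\perp=(\g{a}\oplus\g{n})\ominus\tilde{\g{s}}$. This is the set of vectors of $\g{a}\oplus\g{n}$ that are orthogonal to $\g{s}$. Since $\theta\g{n}\perp\g{s}$, we have
\[
\g{q}=\{H'+\xi_Y: H'\in\g{a},\ Y\in\g{n},\ H'+Y\in\tilde{\g{s}}^\perp\}.
\]
In particular $\g{b}\subseteq\g{q}$. Let $H\in\g{b}$ and $H'+Y\in\tilde{\g{s}}^\perp$. By~\eqref{eq:polar}, the vector $[H,H'+\xi_Y]=(1+\theta)[H,Y]$ is orthogonal to $\g{s}$. Hence $[H,H'+Y]=[H,Y]$ is orthogonal to $\g{s}$ too. So $\ad(H)$ preserves $\tilde{\g{s}}^\perp$. It is self-adjoint and preserves $\g{a}\oplus\g{n}$, so it also preserves $\tilde{\g{s}}$.

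Together with~\eqref{eq:normalize}, this shows that $\tilde{\g{s}}$ is invariant under $\g{z}\oplus\g{b}=\g{a}$. Therefore $\tilde{\g{s}}$ is the sum of its intersections with $\g{a}$ and with the root spaces, and $\tilde{\g{s}}\cap\g{a}=\g{z}$. Define $\g{u}_\lambda=\tilde{\g{s}}\cap\g{g}_\lambda$ and $\g{v}_\lambda=\g{g}_\lambda\ominus\g{u}_\lambda$. Then $\tilde{\g{s}}^\perp=\g{b}\oplus\g{v}$, which gives the formula for $\g{q}$. By~\eqref{eq:normalize}, $\g{s}_{\g{t}}$ preserves $\g{u}_\lambda$. It acts on $\g{g}_\lambda$ by skew-adjoint maps, so it preserves $\g{v}_\lambda$.
\end{proof}

Observe that a vector of $\g{n}$ is orthogonal to $\g{s}$ if and only if it lies in $\g{v}$.

\subsection{The torus part}\hfill

We now show that $\g{s}$ can be replaced by $\tilde{\g{s}}$. When $\g{v}$ is an abelian subspace of a simple root space, this is~\cite[Proposition~4.8]{DL1}, and the last computation in the following proof is taken from there.

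\begin{lemma}\label{lem:torus}
We have $[\g{s}_{\g{t}},\g{q}]=0$.
\end{lemma}

\begin{proof}
Let $\lambda\in\Sigma^+$ and $U,V\in\g{v}_\lambda$. We first prove that $[U,V]\in\g{v}$.

Suppose that $\lambda$ does not vanish on $\g{z}$. Then $\g{u}_{2\lambda}=[\g{z},\g{u}_{2\lambda}]\subseteq\g{s}$ by~\eqref{eq:normalize}. For $X\in\g{u}_{2\lambda}$, it follows from~\eqref{eq:polar} and~\eqref{eq:brackets} that
\[
0=\langle[\xi_U,\xi_V],X\rangle=\langle[U,V],X\rangle.
\]
As $[U,V]\in\g{g}_{2\lambda}$, we get $[U,V]\in\g{v}$.

Suppose now that $\lambda$ vanishes on $\g{z}$. Then $H_\lambda\in\g{b}\subseteq\g{q}$. The subalgebra $\hat{\g{q}}$ contains $\xi_U=(1-\theta)U$ and $[H_\lambda,\xi_U]=\lvert\lambda\rvert^2(1+\theta)U$, so it contains $U$. In the same way it contains $V$, and hence $[U,V]$. By~\eqref{eq:polar}, $[U,V]$ is orthogonal to $\g{s}$, so again $[U,V]\in\g{v}$.

In both cases $(1+\theta)[U,V]$ is orthogonal to $\g{s}$. So is $[\xi_U,\xi_V]$, and therefore so is their difference $(1+\theta)[\theta U,V]$. This vector lies in $\g{k}_0$, so it is orthogonal to $\g{s}_{\g{t}}$. For $T\in\g{s}_{\g{t}}$ we obtain
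\[
0=\langle(1+\theta)[\theta U,V],T\rangle=2\langle[\theta U,V],T\rangle=2\langle V,[T,U]\rangle.
\]
By Proposition~\ref{prop:split} we may take $V=[T,U]$, which gives $[T,U]=0$. Thus $\g{s}_{\g{t}}$ centralizes $\g{v}$ and $\theta\g{v}$. It also centralizes $\g{b}$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:AN}
The subspace $\tilde{\g{s}}$ is a subalgebra of $\g{a}\oplus\g{n}$, and the corresponding connected subgroup $\tilde{S}$ has the same orbits as $S$.
\end{proposition}

\begin{proof}
The abelian algebra $\g{s}_{\g{t}}$ normalizes $\g{s}$. Hence $\hat{\g{s}}=\g{s}_{\g{t}}+\g{s}=\g{s}_{\g{t}}\oplus\tilde{\g{s}}$ is a subalgebra of $\g{t}\oplus\g{a}\oplus\g{n}$, and both $\g{s}$ and $\tilde{\g{s}}=\hat{\g{s}}\cap(\g{a}\oplus\g{n})$ are ideals of it. Let $\hat{S}$ and $C$ be the connected subgroups with Lie algebras $\hat{\g{s}}$ and $\g{s}_{\g{t}}$. Then $\hat{S}=SC=\tilde{S}C$.

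The group $C$ fixes $o$ and, by Lemma~\ref{lem:torus}, acts trivially on $\g{q}$. So it fixes every point $p$ of the section $\Exp(\g{q})\cdot o$. For each such $p$ we get $S\cdot p=\hat{S}\cdot p=\tilde{S}\cdot p$. These sets cover $M$, because the section meets all orbits of $S$.
\end{proof}

\subsection{The case $\g{s}\subseteq\g{a}\oplus\g{n}$}\hfill

The group $\tilde{S}$ is closed and its orbits are the leaves of $\F$. We replace $S$ by $\tilde{S}$, so that
\[
\g{s}=\g{z}\oplus\g{u},\qquad\g{q}=\g{b}\oplus(1-\theta)\g{v},
\]
and~\eqref{eq:polar} still holds. It remains to prove that $(\g{b},\g{v})$ is admissible. Define
\[
\Phi=\{\alpha\in\Lambda:\g{v}_\alpha\neq0\}.
\]

\begin{lemma}\label{lem:ideal}
The subspace $\g{u}$ is an ideal of $\g{n}$, and $\g{v}$ is the subalgebra generated by the $\g{v}_\alpha$ with $\alpha\in\Phi$.
\end{lemma}

\begin{proof}
Let $\lambda,\mu,\nu\in\Sigma^+$, $U\in\g{v}_\lambda$, $V\in\g{v}_\mu$ and $X\in\g{u}_\nu$. By~\eqref{eq:polar}, $X$ is orthogonal to
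\[
[\xi_U,\xi_V]=[U,V]+[\theta U,\theta V]-[\theta U,V]-[U,\theta V].
\]
The four terms lie in $\g{g}_{\lambda+\mu}$, $\g{g}_{-\lambda-\mu}$, $\g{g}_{\mu-\lambda}$ and $\g{g}_{\lambda-\mu}$, respectively. If $\nu=\lambda+\mu$, only the first can pair nontrivially with $X$, and so $\langle[U,V],X\rangle=0$. This proves $[\g{v},\g{v}]\subseteq\g{v}$. If $\mu=\lambda+\nu$, only the third can, and so $\langle V,[U,X]\rangle=-\langle[\theta U,V],X\rangle=0$. This proves $[\g{v},\g{u}]\subseteq\g{u}$.

Since $\g{u}=\g{s}\cap\g{n}$ is a subalgebra, it is an ideal of $\g{n}$. The orthogonal projection $\g{n}\to\g{v}$ is therefore a surjective homomorphism. It maps the generating subspaces $\g{g}_\alpha$, $\alpha\in\Lambda$, onto the $\g{v}_\alpha$.
\end{proof}

For a component $\Psi$ of $\Phi$, let $\g{v}^\Psi\subseteq\g{n}^\Psi$ be the subalgebra generated by the $\g{v}_\alpha$ with $\alpha\in\Psi$. The algebras $\g{n}^\Psi$ commute with one another, so Lemma~\ref{lem:ideal} gives $\g{v}=\bigoplus_\Psi\g{v}^\Psi$.

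\begin{lemma}\label{lem:full}
Let $\alpha\in\Phi$. If $\alpha$ is adjacent to some $\beta\in\Phi$, or if $\g{v}_\alpha$ is not abelian, then $\g{v}_\alpha=\g{g}_\alpha$.
\end{lemma}

\begin{proof}
Suppose that $\g{u}_\alpha$ contains a nonzero vector $X$. If $\beta\in\Phi$ is adjacent to $\alpha$, let $k\geq1$ be as in Lemma~\ref{lem:sl2}(ii). Since $\g{u}$ is an ideal, $\g{g}_{\beta+k\alpha}=\ad(X)^k\g{g}_\beta\subseteq\g{u}$. On the other hand, take nonzero vectors $U\in\g{v}_\alpha$ and $V\in\g{v}_\beta$. By the same lemma, $\ad(U)^kV$ is a nonzero vector of $\g{g}_{\beta+k\alpha}$, and it lies in the subalgebra $\g{v}$. This is a contradiction.

Moreover, Lemma~\ref{lem:sl2}(i) gives $\g{g}_{2\alpha}=[X,\g{g}_\alpha]\subseteq\g{u}$. Hence $[\g{v}_\alpha,\g{v}_\alpha]\subseteq\g{u}\cap\g{v}=0$, and $\g{v}_\alpha$ is abelian.
\end{proof}

\begin{lemma}\label{lem:b}
Let $\lambda,\mu\in\Sigma^+$.
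\begin{enumerate}[\rm (i)]
\item If $\g{v}_\lambda\neq0$, then $H_\lambda\in\g{b}$ or $H_\lambda\in\g{z}$.
\item If $[\g{v}_\lambda,\g{v}_\mu]\neq0$, then $H_\lambda+H_\mu\in\g{b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use that $\g{q}$ is a Lie triple system orthogonal to $\g{z}$. Let $V\in\g{v}_\lambda$ be nonzero. For all $H\in\g{b}$ and $H'\in\g{z}$,
\[
0=\langle[\xi_V,[\xi_V,H]],H'\rangle=\langle[\xi_V,H],[\xi_V,H']\rangle=2\lvert V\rvert^2\lambda(H)\lambda(H').
\]
Thus $\lambda$ vanishes on $\g{z}$ or on $\g{b}$, which is~(i).

Now let $U\in\g{v}_\lambda$ and $V\in\g{v}_\mu$ be such that $W=[U,V]\neq0$. By Lemma~\ref{lem:ideal}, $\xi_W\in\g{q}$. For all $H'\in\g{z}$, we get from~\eqref{eq:brackets} that
\[
0=\langle[\xi_W,[\xi_U,\xi_V]],H'\rangle=\langle[\xi_U,\xi_V],[\xi_W,H']\rangle=-2\lvert W\rvert^2(\lambda+\mu)(H').
\]
This proves~(ii).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:B}]
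Let $\Psi$ be a component of $\Phi$. We distinguish three cases.

Suppose that $\lvert\Psi\rvert\geq2$. Each $\alpha\in\Psi$ is adjacent to some $\beta\in\Psi$, so $\g{v}_\alpha=\g{g}_\alpha$ by Lemma~\ref{lem:full}. Hence $\g{v}^\Psi=\g{n}^\Psi$. For such $\alpha$ and $\beta$ we have $[\g{v}_\alpha,\g{v}_\beta]\neq0$ by Lemma~\ref{lem:sl2}(ii), and so $H_\alpha+H_\beta\in\g{b}$ by Lemma~\ref{lem:b}(ii). By Lemma~\ref{lem:b}(i), each of the linearly independent vectors $H_\alpha$, $H_\beta$ lies in $\g{b}$ or in $\g{z}$. Their sum has zero projection to $\g{z}$, so both lie in $\g{b}$. Therefore $\g{a}^\Psi\subseteq\g{b}$, and $\Psi$ has type~(I).

Suppose that $\Psi=\{\alpha\}$ and $\g{v}_\alpha$ is not abelian. Then $\g{v}_\alpha=\g{g}_\alpha$ by Lemma~\ref{lem:full}, so $\g{v}^\Psi=\g{n}^\Psi$. Also $H_\alpha\in\g{b}$ by Lemma~\ref{lem:b}(ii). Again $\Psi$ has type~(I).

Suppose that $\Psi=\{\alpha\}$ and $\g{v}_\alpha$ is abelian. Then $\g{v}^\Psi=\g{v}_\alpha$, and we apply Lemma~\ref{lem:b}(i). If $H_\alpha\in\g{z}$, then $\Psi$ has type~(III). If $H_\alpha\in\g{b}$, it has type~(II) when $\g{v}_\alpha\neq\g{g}_\alpha$. When $\g{v}_\alpha=\g{g}_\alpha$ it has type~(I), since then $\g{g}_{2\alpha}=0$.

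In all cases $\g{a}^\Psi$ is contained in $\g{b}$ or orthogonal to $\g{b}$. The sum $\g{a}=\g{a}_\Phi\oplus\bigoplus_\Psi\g{a}^\Psi$ is orthogonal, so $\g{b}=(\g{b}\cap\g{a}_\Phi)\oplus\bigoplus_\Psi(\g{b}\cap\g{a}^\Psi)$. Thus $(\g{b},\g{v})$ is admissible and $\g{s}=\g{s}_{\g{b},\g{v}}$.
\end{proof}

\section{Proof of Theorem~\ref{th:C}}\label{sec:proofC}

Write $S=S_{\g{b},\g{v}}$ and $S'=S_{\g{b}',\g{v}'}$. We use the notation $\g{s}=\g{z}\oplus\g{u}$ and $u(\lambda)$ of Section~\ref{sec:examples}, with primes for the second pair.

Assume first that there is $\sigma\in\Gamma$ as in the statement. Solonenko~\cite{Sol2} proved that every automorphism of $\Sigma$ that preserves multiplicities is induced by an automorphism of $\g{g}$ that commutes with $\theta$ and preserves $\g{a}$. Let $\phi$ be such a lift of $\sigma$. On each simple ideal, the forms $\mathcal{B}$ and $\phi^*\mathcal{B}$ are multiples of the Killing form. They agree on $\g{a}$, which meets every simple ideal nontrivially, so they are equal. Hence $\phi$ is induced by an isometry that fixes $o$. As $\sigma$ permutes $\Lambda$, the pair $(\g{b}',\phi\g{v})$ is admissible, and this isometry carries $\F_{\g{b},\g{v}}$ to $\F_{\g{b}',\phi\g{v}}$. The latter is congruent to $\F_{\g{b}',\g{v}'}$ by Lemma~\ref{lem:choices}.

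For the converse, assume that the two foliations are congruent. We first pass from the foliations to the groups. The argument is the usual one for the conjugacy of maximal triangular subgroups~\cite{Vinberg}.

\begin{lemma}\label{lem:conjugate}
There is an isometry $f$ of $M$ such that $\Ad(f)\g{s}=\g{s}'$.
\end{lemma}

\begin{proof}
Choose an isometry $f_1$ such that $S_1=f_1Sf_1^{-1}$ has the same orbits as $S'$, and let $n$ be their dimension. Let $L$ be the closed subgroup of $G$ consisting of the elements that map each of these orbits to itself. It contains $S_1$ and $S'$. Since $S_1$ is transitive on $L\cdot o$, we have $L=(L\cap K)S_1$. So the $L$-orbit of $\g{s}_1$ in the Grassmannian of $n$-planes of $\g{g}$ is compact. We view this orbit in the projective space of $\bigwedge^n\g{g}$, on which $S'\subseteq AN$ acts by triangular matrices. By Theorem~\ref{th:Vinberg}, there is $h\in L$ such that $\g{s}'$ normalizes $\g{s}_2=\Ad(h)\g{s}_1$.

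Then $\g{r}=\g{s}_2+\g{s}'$ is a solvable subalgebra of $\g{l}$. By Lie's theorem, $\ad(\g{r})$ is triangular in some basis of $\g{g}\otimes\mathbb{C}$. The diagonal entries are real on $\g{s}_2$ and on $\g{s}'$, because these algebras are conjugate to subalgebras of $\g{a}\oplus\g{n}$. Hence $\ad(X)$ has real eigenvalues for all $X\in\g{r}$, which implies $\g{r}\cap\g{k}=0$. It follows that $\dim\g{r}\leq\dim(L\cdot o)=n$. Both $\g{s}_2$ and $\g{s}'$ have dimension $n$, so they coincide, and we take $f=hf_1$.
\end{proof}

\begin{lemma}\label{lem:Bruhat}
There is an isometry $k$ that fixes $o$, normalizes $\g{a}$, and satisfies $\Ad(k)\g{z}=\g{z}'$ and $\Ad(k)\g{u}=\g{u}'$.
\end{lemma}

\begin{proof}
Let $f$ be as in Lemma~\ref{lem:conjugate}. The group $G$ is transitive on $M$, and $K$ is transitive on the Weyl chambers of $\g{p}$. So $f=gk_1$, where $g\in G$ and $k_1$ is an isometry that fixes $o$ and normalizes $\g{a}$ and $\g{n}$. Applying the Bruhat decomposition $G=N\,N_K(\g{a})\,AN$ to $g$, we get $f=g_1^{-1}kg_2$, where $g_1,g_2\in AN$ and $k$ fixes $o$ and normalizes $\g{a}$. Thus $\Ad(k)$ maps $\Ad(g_2)\g{s}$ onto $\Ad(g_1)\g{s}'$.

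The algebra $\Ad(g_2)\g{s}$ is contained in $\g{a}\oplus\g{n}$, and its projection to $\g{a}$ is $\g{z}$. Its $\ad$-nilpotent elements are those lying in $\g{n}$. They form the subspace $\Ad(g_2)\g{u}$, which equals $\g{u}$ by Lemma~\ref{lem:u}(i). The same statements hold for $\Ad(g_1)\g{s}'$, with $\g{z}'$ and $\g{u}'$. The lemma follows, because $\Ad(k)$ commutes with the orthogonal projection to $\g{a}$ and preserves nilpotency.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:C}]
Consider the orthogonal transformations $\sigma$ of $\g{a}$ that preserve $\Sigma$ and the multiplicities, and satisfy
\begin{equation}\label{eq:sigma}
\sigma\g{b}=\g{b}',\qquad u'(\sigma\lambda)=u(\lambda)\quad\text{for all }\lambda\in\Sigma.
\end{equation}
By Lemma~\ref{lem:Bruhat}, $\Ad(k)\vert_{\g{a}}$ is one of them. Choose one that sends the least possible number of positive roots to negative roots.

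Suppose that $\sigma\alpha$ is negative for some $\alpha\in\Lambda$. Then $u(\alpha)=u'(\sigma\alpha)=0$. By Lemma~\ref{lem:u}(iii), $\alpha\in\Phi$ and $u$ vanishes on all roots proportional to $\alpha$. By Lemma~\ref{lem:u}(ii), $s_\alpha$ preserves $\g{b}$ and the function $u$. Hence $\sigma s_\alpha$ also satisfies~\eqref{eq:sigma}. But $s_\alpha$ permutes $\Sigma^+\setminus\{\alpha,2\alpha\}$, and $\sigma s_\alpha\alpha=-\sigma\alpha$ is positive. So $\sigma s_\alpha$ sends fewer positive roots to negative roots than $\sigma$ does, contrary to our choice.

Therefore $\sigma$ preserves $\Sigma^+$, hence also $\Lambda$, and $\sigma\in\Gamma$. Finally, for $\alpha\in\Lambda$,
\[
\dim(\g{v}\cap\g{g}_\alpha)=\dim\g{g}_\alpha-u(\alpha)=\dim\g{g}_{\sigma\alpha}-u'(\sigma\alpha)=\dim(\g{v}'\cap\g{g}_{\sigma\alpha}).\qedhere
\]
\end{proof}

\end{document}
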